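\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}
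\newcommand{\sV}{\mathcal V}
\newcommand{\MW}{\mathrm{MW}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\title[Elliptic surfaces of large rank]{A dimension bound for families of elliptic surfaces of large Mordell--Weil rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sM_n$ be the moduli space of complex elliptic surfaces of height $n$ over $\PP^1$, which has dimension $10n-2$. We show that the locus of surfaces of Mordell--Weil rank at least $r$ has dimension at most $440n/(r+40)+8$. For fixed $r$, the earlier bounds grow like $9n$, however large $r$ is. We also treat base curves of any genus and families of quadratic twists.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the number of moduli of an elliptic surface with many independent sections. We fix the notation first and then state the results.

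\subsection*{Notation}
An \emph{elliptic surface} is a relatively minimal elliptic fibration with a zero section over a smooth projective complex curve, whose genus we call $q$. Equivalently, it is an elliptic curve $E$ over the function field of that curve. Isomorphisms are allowed to act on the base. The minimal invariant differentials of $E$ generate the Hodge line bundle $\sL$. Its degree $n$ is the \emph{height}, and the minimal discriminant has degree $12n$. We always assume $n\ge1$, so the Mordell--Weil group is finitely generated. We write $N$ for the degree of the conductor, in which multiplicative fibres count once and additive fibres twice. Thus $N\le 12n$.

A \emph{family with $d$ moduli} is an algebraic family of elliptic surfaces over an irreducible variety of dimension $d$ in which each isomorphism class occurs at most countably often. The numbers $q$, $n$, $N$ and the rank of a family are those of its very general member.

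For $q=0$ and $n\ge2$ there is a coarse moduli space $\sM_n$ of dimension $10n-2$ \cite{miranda}. The surfaces of rank at least $r$ form a countable union of subvarieties $\MW_{n,r}\subset\sM_n$. Its dimension is by definition the largest dimension of one of these subvarieties.

\subsection*{Previous and new results}
Whether ranks of elliptic curves over $\C(t)$ are bounded is an old question. The largest rank we know of is $68$, attained by Shioda's curve $y^2=x^3+t^{360}+1$ \cite{shioda}. A weaker expectation is that large rank is rare, and increasingly so as the rank grows. Over $\Q$, the heuristic of Park, Poonen, Voight and Wood \cite{ppvw} predicts that the number of curves of rank at least $r$ and naive height at most $H$ is about a power of $H$ whose exponent decreases to zero with $r$. Over $\C(t)$ the analogue of this exponent is $\dim \MW_{n,r}/n$. Infinitesimal variations of Hodge structure give the following bounds.

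\begin{known}[Cox \cite{cox}, Kloosterman \cite{kloosterman}]
Let $n\ge2$ and $1\le r\le 10n-2$.
\begin{enumerate}
\item[(i)] $\dim \MW_{n,1}\le 9n-1$.
\item[(ii)] The part of $\MW_{n,r}$ where the $j$-invariant is non-constant has dimension at most $10n-r-2$.
\end{enumerate}
\end{known}

For fixed $r$ and large $n$ these bounds allow nine tenths of all moduli. To our knowledge it has been open whether the true proportion tends to zero as $r\to\infty$. We prove that it does.

\begin{mainthm}
Consider a family of elliptic surfaces with $d$ moduli, of height $n\ge1$ and rank at least $r\ge1$, over base curves of genus $q$. Then:\\
(a) One has
$$
d\le \frac{440\,n}{r+40}+2q+8 .
$$
(b) More generally, let $\kappa\in[2,12]$ satisfy $N\le\kappa n$, and put $c=\kappa\sqrt{\kappa-1}$. Then
$$
d\le \frac{(\kappa-1)\,c\,n}{r+c}+2q+\kappa-4 .
$$
\end{mainthm}

There is no hypothesis on the $j$-invariant, the singular fibres or the heights of the sections. For $q=0$, part (a) improves on the earlier bounds for every fixed $r\ge9$ once $n$ is large. It also shows that surfaces over $\PP^1$ of rank at least $\varepsilon n$ have at most $440/\varepsilon+8$ moduli, whatever their height. Part (b) gives a similar bound for the quadratic twists of a fixed curve (Corollary \ref{cor}).

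We do not prove that ranks are bounded, or that surfaces of large rank are pullbacks of rigid ones. The rate $1/r$ is, however, the limit of what can be proved without a new bound for ranks: any faster decay would imply that the rank over $\C(t)$ is $o(n)$ (Example \ref{sharp}).

The proof runs as follows. The $r$ sections map the base curves of the family to the moduli space of elliptic curves with $r$ marked points, where they sweep out a variety $Y$. If the family has many moduli, then some subsheaf of $T_Y$ has large slope along these curves. We differentiate the periods and the elliptic logarithms repeatedly in the directions of this subsheaf and form a Wronskian of order $\ell$. The slope contributes a term quadratic in $\ell$ to its degree. The poles contribute only a term linear in $\ell$, because just two columns are singular. The logarithms are independent enough to force $\ell$ to be comparable with $r$, and this bounds the slope.

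Several of these steps have precedents. Differentiating elliptic logarithms is Manin's method \cite{manin}. Bounding degrees by the poles of a Wronskian is the method of Voloch \cite{voloch} and Brownawell--Masser \cite{bm} for unit equations. M\"uller-Stach and Zuo \cite{mz} consider the Higgs field along a Shimura curve in the normal directions, which they call its thickening, and compare it with the Harder--Narasimhan filtration of the normal bundle. Section \ref{s2} uses a version of this construction of arbitrary order. The treatment of tensor powers is due to Ramanan and Ramanathan \cite{rr}. The rational curves in Section \ref{s3} come from the theorem of Campana and P\u aun \cite{cp}, which extends work of Bogomolov and McQuillan \cite{bmq}. Lehmann, Riedl and Tanimoto \cite{lrt} also use such foliations to study families of curves.

\section{Normal sheaves and slopes}\label{s1}

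Fix a family as in Theorem \ref{main}, with parameter space $S$ of dimension $d$. After shrinking $S$, it is smooth and the base curves form a smooth projective family $X\to S$. Let $C$ be the generic fibre, a curve of genus $q$ over $k=\C(S)$, and put $F=k(C)=\C(X)$. The family is given by an elliptic curve $E$ over $F$. The closed points of $C$ are the prime divisors of $X$ which dominate $S$. All degrees on $C$ are taken over $k$, and all derivations are $\C$-linear.

The sections of the members of the family are parametrized by countably many $S$-schemes of finite type. So, after a generically finite base change, there are $\Z$-linearly independent points $P_1,\dots,P_r\in E(F)$. We replace them by multiples which reduce to smooth points of the minimal Weierstrass model at every closed point of $C$.

Write $E$ as $y^2=4x^3-g_2x-g_3$ and $P_a=(x_a,y_a)$. Then $y_1\ne0$, and we may assume $x_1\ne0$ after doubling $P_1$ if necessary. There is a unique rescaling $(x,y)\mapsto(u^2x,u^3y)$ after which $x_1=y_1$. We make this rescaling and put
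$$
K=\C(g_2,g_3,x_1,y_1,\dots,x_r,y_r)\subset F,\qquad T=\Der(K),\qquad m=\dim_KT .
$$
The values of these generators of $K$ at a point of $X$ depend only on the isomorphism class of $(E,P_1,\dots,P_r)$ at that point.

Restriction of derivations is a surjection $\Der(F)\to T\otimes_KF$. Let $\sT$ be the image of $T_X|_C$ under it. This is a vector bundle of rank $m$ on $C$.

\begin{lemma}\label{count}
One has $d\le\deg\sT+m+2q-3$.
\end{lemma}

\begin{proof}
The map $T_{C/k}\to\sT$ is non-zero, since otherwise $K\subset k$ and $n=0$. Its cokernel $\sN$, the normal sheaf, has rank $m-1$ and degree $\deg\sT+2q-2$. It is a quotient of $T_X|_C/T_{C/k}=\Der(k)\otimes_k\sO_C$. Hence it contains $\sO_C^{m-1}$ with a torsion quotient, and
$$
h^0(\sN)\le m-1+\deg\sN .
$$
It remains to see that $\Der(k)\to H^0(\sN)$ is injective. An element $\partial$ of the kernel has, locally on $C$, a unique lift to a section of $T_X|_C$ which kills $K$. These lifts glue to a regular vector field on the part of $X$ over a dense open subset of $S$. Its flow identifies the fibres of $X\to S$ along a trajectory of $\partial$, and it preserves $g_2$ and $g_3$. If $\partial\neq0$, this gives uncountably many isomorphic members of the family, which is excluded.
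\end{proof}

To bound $\deg\sT$ we need only those subbundles which are defined over $K$.

\begin{definition}
A \emph{$K$-bundle} is a finite-dimensional $K$-vector space $V$ together with a vector bundle $\sV$ on $C$ whose generic fibre is $V\otimes_KF$. A subspace of $V$ is given the corresponding saturated subbundle of $\sV$, and a quotient of $V$ is given the image of $\sV$. The degree and the slope of a $K$-bundle are those of the vector bundle.
\end{definition}

We recall a result of Kempf \cite{kempf} and Ramanan--Ramanathan \cite[Prop.~1.12]{rr}, for the group $\mathrm{GL}(U)$.

\begin{theorem}\label{kempf}
Let $U$ be a finite-dimensional vector space over a field $K$ of characteristic zero, and let $0\ne u\in U^{\otimes e}$ with $e\ge1$. There are a flag $0=U_0\subset U_1\subset\dots\subset U_s=U$ over $K$ and integers $w_1>\dots>w_s$ with the following property. Let $U_i$ consist of the vectors of weight at least $w_i$, and filter $U^{\otimes e}$ by total weight. Let $\bar u\in\gr^w(U^{\otimes e})$ be the leading term of $u$. Then for some integers $b,p>0$ there is a homogeneous polynomial map of degree $p$
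$$
\Psi:\gr^w(U^{\otimes e})\longrightarrow\bigotimes_i\det(U_i/U_{i-1})^{\otimes bw_i}
$$
which is equivariant for $\prod_i\mathrm{GL}(U_i/U_{i-1})$ and satisfies $\Psi(\bar u)\ne0$.
\end{theorem}

\begin{lemma}\label{tensor}
If every non-zero quotient of a $K$-bundle $V$ has slope at least $\mu$, then every non-zero quotient of $V^{\otimes i}$ has slope at least $i\mu$.
\end{lemma}

\begin{proof}
The determinant of a quotient of $V^{\otimes i}$ of rank $\rho$ is a quotient of $V^{\otimes i\rho}$. Put $U=V^\vee$; its subspaces have slope at most $-\mu$. It suffices to show that the subbundle $\sA\subset\sU^{\otimes e}$ defined by a line $Ku\subset U^{\otimes e}$ has degree at most $-e\mu$.

Apply Theorem \ref{kempf}. The scalars in each factor $\mathrm{GL}(U_i/U_{i-1})$ act on $\gr^w(U^{\otimes e})$ with non-negative weights. Equivariance therefore gives
$$
w_s\ge0,\qquad b\sum_iw_i\dim(U_i/U_{i-1})=ep .
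$$
The subbundles $\sU_i$ filter $\sU^{\otimes e}$ by subbundles, and $\sA$ lies in the step of weight $w$. So $\Psi$ induces a non-zero map $\sA^{\otimes p}\to\bigotimes_i\det(\sU_i/\sU_{i-1})^{\otimes bw_i}$. With $w_{s+1}=0$ we obtain
$$
p\deg\sA\le b\sum_i(w_i-w_{i+1})\deg\sU_i\le-\mu b\sum_i(w_i-w_{i+1})\dim U_i=-\mu ep. \qedhere
$$
\end{proof}

\section{Thickenings of higher order}\label{s2}

Put $\eta=dx/y$. Near a general point of a variety with function field $K$, choose a basis $\omega_1,\omega_2$ of the period lattice of $\eta$, the corresponding quasi-periods $\omega_1',\omega_2'$ of the Weierstrass function $\zeta$, and elliptic logarithms $z_a$ of the points $P_a$. Form the matrix
$$
\Phi=\begin{pmatrix}
\omega_1&\omega_2&z_1\ \cdots\ z_r\\
\omega_1'&\omega_2'&\zeta(z_1)\cdots\zeta(z_r)\\
0&0&I_r
\end{pmatrix}.
$$
By Legendre's relation, $\det\Phi=\pm2\pi\sqrt{-1}$. The inhomogeneous Picard--Fuchs equations \cite{manin} say that the $K$-span of the rows of $\Phi$ is stable under $T$. We regard this span as an abstract $K$-vector space $M$ with basis $\eta,\eta',e_1,\dots,e_r$ and with an integrable connection $\nabla$, the Gauss--Manin connection. For any local choice of periods and logarithms, the columns of $\Phi$ are horizontal linear forms on $M$. We call them $\omega_1,\omega_2,z_1,\dots,z_r$, after their values on $\eta$.

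The quotient of $M$ by the span of the $e_a$ is $H^1_{\mathrm{dR}}(E/K)$. The coefficient of $\eta'$ in $\nabla_\xi\eta$ is the Higgs field of $E$ in the direction $\xi$. It vanishes if and only if $\xi$ kills the $j$-invariant $j\in K$.

\begin{definition}
Let $G\subset T$ be a non-zero subspace, with subbundle $\sG\subset\sT$. Let $M_i\subset M$ be spanned by the vectors $\nabla_{\xi_1}\cdots\nabla_{\xi_e}\eta$ with $0\le e\le i$ and $\xi_1,\dots,\xi_e\in G$, and put $M_{-1}=0$. The \emph{thickening of order $i$ in the directions of $G$} is the surjection
$$
\theta_i:G^{\otimes i}\otimes K\eta\longrightarrow M_i/M_{i-1},\qquad
\xi_1\otimes\dots\otimes\xi_i\otimes\eta\longmapsto\nabla_{\xi_1}\cdots\nabla_{\xi_i}\eta .
$$
It is $K$-linear by the Leibniz rule. Let $\Gamma_i$ be the image of $\sG^{\otimes i}\otimes\sL$ in $(M_i/M_{i-1})\otimes_KF$.
\end{definition}

We do not assume that $G$ is closed under brackets. Each $\Gamma_i$ is a vector bundle on $C$, and $\Gamma_0=\sL$.

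\begin{lemma}\label{first}
The map $\theta_1$ is injective, so that $\Gamma_1=\sG\otimes\sL$.
\end{lemma}

\begin{proof}
If $\nabla_\xi\eta\in K\eta$, then $\xi$ kills $\omega_2/\omega_1$ and all $z_a/\omega_1$. These ratios determine $(E,P_1,\dots,P_r)$ up to isomorphism, and the generators of $K$ are meromorphic functions of them. Hence $\xi=0$.
\end{proof}

Let $v$ be a closed point of $C$, and let $\eta_v$ be the differential $dx/y$ of a Weierstrass equation which is minimal at $v$. It generates $\sL$ at $v$. Near a general point of the corresponding divisor of $X$, take local coordinates $(s,t_1,\dots,t_d)$ in which the divisor is $s=0$.

\begin{lemma}\label{local}
The periods of $\eta_v$ and the logarithms with respect to $\eta_v$ can be chosen as follows.\\
(a) The logarithms $z_1,\dots,z_r$ are holomorphic across $s=0$.\\
(b) If the reduction at $v$ is good, both periods are holomorphic units.\\
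(c) If it is multiplicative, $\omega_1$ is a holomorphic unit and $\omega_2=O(|\log s|)$.\\
(d) If it is additive, $|\omega_1|\asymp|s|^{-\alpha}$ and $\omega_2=O(|s|^{-\alpha}|\log s|)$ for some $\alpha\le5/6$.\\
The estimates hold on sectors in $s$, uniformly in the other coordinates.
\end{lemma}

\begin{proof}
The smooth points of the fibres of the minimal model form a family of connected commutative Lie groups. Its exponential map is surjective and locally biholomorphic. Each $P_a$ is a section of this family, which gives (a). Parts (b) and (c) are classical; in (c) one takes for $\omega_1$ the period over the vanishing cycle.

For (d), let $e$ be the minimum of $3\ord_v g_2$ and $2\ord_v g_3$, computed for the minimal equation. Minimality gives $e\le10$. Put $s=\sigma^{12}$. The equation with coefficients $g_2/\sigma^{4e}$ and $g_3/\sigma^{6e}$ has good or multiplicative reduction, and its differential is $\sigma^e\eta_v$. So (d) follows from (b) and (c), with $\alpha=e/12$.
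\end{proof}

The next bound is linear in the order of the thickening and does not depend on $r$.

\begin{proposition}\label{wronskian}
Let $\ell\ge1$.\\
(a) If $G$ does not kill $j$, then $\sum_{i=0}^\ell\deg\Gamma_i\le\ell N$.\\
(b) If $G$ kills $j$, then $\sum_{i=0}^\ell\deg\Gamma_i\le n+\ell N/2$.
\end{proposition}

\begin{proof}
Put $h=\dim M_\ell$. The line bundle $\sA=\bigotimes_{i\le\ell}\det\Gamma_i$ has generic fibre $\det M_\ell\otimes_KF$. We first describe a generator of $\sA$ at a closed point $v$.

Extend $\nabla$ to $M\otimes_KF$. By the definition of $\sT$, a local basis of $\sG$ at $v$ lifts to vector fields on $X$ which are regular at $v$. Apply the words of length $i$ in these vector fields to $\eta_v$. By the Leibniz rule the results lie in $M_i\otimes_KF$, and their classes generate $\Gamma_i$ at $v$. By Nakayama's lemma some of them form a basis. Hence $\sA$ is generated at $v$ by an element
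$$
\lambda_v=D_1\eta_v\wedge\dots\wedge D_h\eta_v ,
$$
where $D_1,\dots,D_h$ are differential operators on $X$ of order at most $\ell$ which are regular at $v$. Below we use the periods and logarithms of Lemma \ref{local}.

(a) Here $M_\ell$ surjects onto $H^1_{\mathrm{dR}}(E/K)$. So there is a set $A$ of $h-2$ indices such that the coefficients of $\eta$, $\eta'$ and the $e_a$ with $a\in A$ are coordinates on $M_\ell$. Their determinant is a non-zero linear form $W:\det M_\ell\to K$, which does not depend on $v$. The columns of $\Phi$ are horizontal, so Legendre's relation gives
\begin{equation}\label{minor}
\pm2\pi\sqrt{-1}\;W(\lambda_v)=\det\bigl(D_p\omega_1,\ D_p\omega_2,\ (D_pz_a)_{a\in A}\bigr)_{1\le p\le h}.
\end{equation}
Expand the $D_p$ in local coordinates. Then \eqref{minor} becomes a combination, with holomorphic coefficients, of determinants of the same shape in which the operators are \emph{distinct} monomials $\partial^\beta$ with $|\beta|\le\ell$. The columns belonging to the $z_a$ are holomorphic. In the two period columns, Cauchy's estimates show that each derivative in $s$ costs a factor $|s|^{-1}$, while the other derivatives cost nothing.

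It follows that $W(\lambda_v)$ is regular if $v$ is good. If $v$ is multiplicative, it is $O(|s|^{-\ell}|\log s|)$. Suppose that $v$ is additive. At most one of the monomials is $\partial_s^\ell$, so
$$
W(\lambda_v)=O\bigl(|s|^{-(2\ell-1)-2\alpha}|\log s|\bigr),\qquad 2\alpha<2 .
$$
Since $W(\lambda_v)\in F$, its order at $v$ is an integer. In the three cases this order is therefore at least $0$, $-\ell$ and $-2\ell$. Thus $W$ maps $\sA$ into the line bundle of $\ell$ times the conductor, and $\deg\sA\le\ell N$.

(b) Here the coefficient of $\eta'$ vanishes on $M_\ell$. Choose a set $A$ of $h-1$ indices such that the coefficients of $\eta$ and the $e_a$ with $a\in A$ are coordinates on $M_\ell$. Their determinant, multiplied by $\eta$, is a non-zero map $W:\det M_\ell\to K\eta$. Write $W(\lambda_v)=f_v\eta_v$ with $f_v\in F$. Then
$$
f_v\,\omega_1=\det\bigl(D_p\omega_1,\ (D_pz_a)_{a\in A}\bigr)_{1\le p\le h}.
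$$
If $v$ is good or multiplicative, then $\omega_1$ is a holomorphic unit and $f_v$ is regular. If $v$ is additive, the right-hand side is $O(|s|^{-\alpha-\ell})$, so $\ord_vf_v\ge-\ell$. The additive points have total degree at most $N/2$. Hence $\deg\sA\le\deg\sL+\ell N/2$.
\end{proof}

\section{Elliptic logarithms on rationally connected leaves}\label{s3}

The slopes of subbundles of $\sT$ are bounded above and have bounded denominators. So we can choose a non-zero subspace $G\subset T$ whose slope $\mu$ is maximal among all $K$-subspaces. Every non-zero quotient of $G$ then has slope at least $\mu$, and
\begin{equation}\label{mmu}
\deg\sT\le m\mu .
\end{equation}
Until the proof of the main theorem, $M_i$ and $\Gamma_i$ refer to this $G$. Put $M_\infty=\bigcup_iM_i$. We shall show that $M_\infty$ is large when $\mu>0$, using two known results.

\begin{itemize}
\item \emph{Campana--P\u aun} \cite[Thm.~1.1]{cp}. Let $Y$ be a smooth projective variety and $\sF\subset T_Y$ a foliation. Suppose that all non-zero torsion-free quotients of $\sF$ have positive degree with respect to one movable curve class. Then the leaves of $\sF$ are algebraic, and the closure of a general leaf is rationally connected.
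\item \emph{Manin's theorem of the kernel} \cite{manin}; see also \cite[\S10]{zucker}. Let $E'$ be a non-constant elliptic curve over $\C(t)$. Let $\V$ be the local system of its period lattices on a Zariski open set $U\subset\PP^1$ of good reduction. Then the monodromy of elliptic logarithms defines an injection $E'(\C(t))\otimes\Q\to H^1(U,\V_\Q)$.
\end{itemize}

\begin{proposition}\label{leaves}
Assume $\mu>0$. Then $K$ has a smooth projective model $Y$ on which the foliation $\sF$ generated by $G$ and its iterated brackets has algebraic leaves, the general one having rationally connected closure.
\end{proposition}

\begin{proof}
Every smooth projective model $Y$ of $K$ receives a morphism $f:C\to Y$. By generic flatness of $X\dashrightarrow Y$, only finitely many closed points of $C$ map to points of codimension at least two. The restriction to $K$ of a divisorial valuation of $F$ is trivial or divisorial. So, after blowing up $Y$ \cite[Lemma~2.45]{km}, we may assume that all points of $C$ map to points of codimension at most one.

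The images of the fibres of $X\to S$ define a movable class on $Y$. A torsion-free sheaf $\sA$ on $Y$ is locally free along $f(C)$, and its degree with respect to this class is $\deg f^*\sA$.

Let $\sF_i\subset T_Y$ be the saturated subsheaf spanned by the brackets of at most $i$ elements of $G$, and put $\sF_0=0$. Since $\sT\subset f^*T_Y$, we have $\sG\subset f^*\sF_1$. If $\sA$ is a non-zero torsion-free quotient of $\sF_1$, then the image of $\sG$ in $f^*\sA$ has full rank and slope at least $\mu$. So $\sA$ has slope at least $\mu$. By Lemma \ref{tensor}, applied to the $K$-bundle $(G,f^*\sF_1)$, all non-zero torsion-free quotients of $\sF_1^{\otimes i}$ have positive degree.

Iterated brackets give $\sO_Y$-linear maps $\sF_1^{\otimes i}\to\sF_i/\sF_{i-1}$ which are generically surjective. Torsion sheaves have non-negative degree. Hence all non-zero torsion-free quotients of each $\sF_i/\sF_{i-1}$ have positive degree, and the same follows for $\sF=\bigcup_i\sF_i$. The theorem of Campana and P\u aun now applies.
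\end{proof}

\begin{proposition}\label{rank}
Assume $\mu>0$.\\
(a) If $G$ does not kill $j$, then $\dim M_\infty=r+2$.\\
(b) If $G$ kills $j$, then $\dim M_\infty\ge r/2+1$.
\end{proposition}

\begin{proof}
Choose a dense open set $Y^0\subset Y$ with the following properties. The generators of $K$ embed $Y^0$ in affine space, $E$ has good reduction on it, and $\sF$ is regular on it. Moreover $M_\infty\subset M$ extend to a subbundle of a vector bundle with connection on $Y^0$.

Take a very general point of $Y^0$. The values of $P_1,\dots,P_r$ at this point are independent. By Proposition \ref{leaves} it lies on a rational curve in the closure of its leaf. In case (a), $j$ is not constant on the leaf. Since any two points of the leaf can be joined by a rational curve, we may then assume that $j$ is not constant on our curve.

Let $U\subset\PP^1$ be the preimage of $Y^0$ in the normalization of the curve, and let $E'$ be the pullback of $E$. The $P_a$ remain independent on $E'$. If $E'$ were constant, they would be maps from $\PP^1$ to an elliptic curve, hence constant. The generators of $K$ would then be constant on $U$, which is impossible. So $E'$ is non-constant. By Manin's theorem, the classes $[P_a]$ span a subspace $\Lambda\subset H^1(U,\V_\C)$ of dimension $r$. It is stable under complex conjugation.

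The subbundle $M_\infty$ is stable under $G$, hence under $\sF$, and so it is flat along $U$. It contains $\eta$. Therefore the functions $\omega_1,\omega_2,z_1,\dots,z_r$, restricted to a disc in $U$, span a complex vector space of dimension at most $\dim M_\infty$. We bound this span from below. Suppose that $\sum_ac_az_a$ is a complex linear combination of $\omega_1$ and $\omega_2$, where $c_a\in\C$.

(a) The periods are linearly independent functions. Analytic continuation of the relation shows that $\sum_ac_a[P_a]=0$, so all $c_a$ vanish. Thus the $r+2$ functions are independent.

(b) Now $j$ is constant on $U$, and the Hodge decomposition is a decomposition of local systems $\V_\C=\V'\oplus\overline{\V'}$. Here $\V'$ is the kernel of integration of $\eta$. Analytic continuation shows that $\sum_ac_a[P_a]$ lies in $\Lambda\cap H^1(U,\V')$. This subspace of $\Lambda$ meets its conjugate in zero, so it has dimension at most $r/2$. Hence the functions span a space of dimension at least $1+r/2$.
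\end{proof}

\begin{proposition}\label{slope}
Let $\kappa\in[2,12]$ satisfy $N\le\kappa n$, and put $c=\kappa\sqrt{\kappa-1}$. Then $\mu\le cn/r$.
\end{proposition}

\begin{proof}
We may assume $\mu>0$. Put $h_i=\dim M_i$, and let $\ell$ be the least index with $M_\ell=M_\infty$. By Lemma \ref{first}, $\ell\ge1$. If two consecutive $M_i$ agree, the sequence is constant from there on. So $1=h_0<h_1<\dots<h_\ell$. Put
$$
R=h_\ell-1,\qquad \Sigma=\sum_{i=1}^\ell i\,(h_i-h_{i-1})=\sum_{i=0}^{\ell-1}(h_\ell-h_i).
$$
Lemma \ref{tensor} gives
\begin{equation}\label{lower}
\deg\Gamma_i\ge(h_i-h_{i-1})(i\mu+n)\qquad(i\ge0).
\end{equation}

Assume first that $G$ does not kill $j$. Then $R\ge r$ by Proposition \ref{rank}. Proposition \ref{wronskian}(a) and \eqref{lower} give
\begin{equation}\label{key}
\mu\Sigma\le n(\kappa\ell-R).
\end{equation}
The same two estimates, used in order $i\ge1$, give $h_i\le\kappa i$. Hence $\ell\le R\le\kappa\ell$, and
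$$
h_\ell-h_i\ge\max\{R-\kappa i,\ \ell-i\}\qquad(0\le i\le\ell).
$$
The right-hand side decreases with $i$, so
$$
\Sigma\ge\int_0^\ell\max\{R-\kappa x,\ \ell-x\}\,dx=\frac{\kappa\ell^2-2R\ell+R^2}{2(\kappa-1)} .
$$
It follows that
$$
2(\kappa-1)\bigl(c\Sigma-R(\kappa\ell-R)\bigr)\ge c\kappa\,\ell^2-2\bigl(c+\kappa(\kappa-1)\bigr)R\ell+(c+2\kappa-2)R^2 .
$$
The quadratic form on the right has discriminant $4(\kappa-1)\bigl(\kappa^2(\kappa-1)-c^2\bigr)=0$, so it is non-negative. Thus $\kappa\ell-R\le c\Sigma/R$, and \eqref{key} gives $\mu\le cn/R\le cn/r$.

Assume now that $G$ kills $j$. Then $R\ge r/2$ by Proposition \ref{rank}. Proposition \ref{wronskian}(b) and \eqref{lower} give $\mu\Sigma\le n(\kappa\ell/2-R)$. Since $\Sigma\ge\ell^2/2$, we get
$$
\mu\le n\Bigl(\frac\kappa\ell-\frac{2R}{\ell^2}\Bigr)\le\frac{\kappa^2n}{8R}\le\frac{\kappa^2n}{4r}.
$$
Finally, $\kappa^2/4\le c$ for $2\le\kappa\le12$.
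\end{proof}

\begin{theorem}\label{main}
Consider a family of elliptic surfaces with $d$ moduli, of height $n\ge1$ and rank at least $r\ge1$, over base curves of genus $q$. Then:\\
(a) One has
$$
d\le \frac{440\,n}{r+40}+2q+8 .
$$
(b) More generally, let $\kappa\in[2,12]$ satisfy $N\le\kappa n$, and put $c=\kappa\sqrt{\kappa-1}$. Then
$$
d\le \frac{(\kappa-1)\,c\,n}{r+c}+2q+\kappa-4 .
$$
\end{theorem}

\begin{remark}
For $q=0$ and $n\ge2$ the theorem bounds $\dim\MW_{n,r}$. Indeed, by cutting down the space of Weierstrass equations, one obtains a family over a variety which is finite over a dense open part of any given irreducible subvariety of $\sM_n$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) follows from (b) with $\kappa=12$, because $12\sqrt{11}<40$ and $c/(r+c)$ increases with $c$.

To prove (b), apply Lemma \ref{first} and Proposition \ref{wronskian} to the whole space $T$ in place of $G$, with $\ell=1$. Both $N$ and $n+N/2$ are at most $\kappa n$. So $n+\deg(\sT\otimes\sL)\le\kappa n$, that is,
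\begin{equation}\label{one}
\deg\sT\le(\kappa-1-m)\,n .
\end{equation}
On the other hand, \eqref{mmu} and Proposition \ref{slope} give
\begin{equation}\label{two}
\deg\sT\le mcn/r .
\end{equation}
If $m\ge\kappa-1$, then \eqref{one} and $n\ge1$ give $\deg\sT+m\le\kappa-1$. If $m<\kappa-1$, we add \eqref{one} and \eqref{two} with weights $c/(r+c)$ and $r/(r+c)$. In both cases
$$
\deg\sT+m\le\frac{(\kappa-1)\,c\,n}{r+c}+\kappa-1 .
$$
The theorem now follows from Lemma \ref{count}.
\end{proof}

\begin{corollary}\label{cor}
Fix an elliptic curve $E_0$ over $\C(t)$ and let $r\ge1$. Let $Z$ be an irreducible variety of squarefree polynomials $D$ of degree $\delta$ such that every quadratic twist $E_0^D$ has rank at least $r$. Then
$$
\dim Z\le\frac{21\,\delta}{2r+14}+O(1),
$$
where the implied constant depends only on $E_0$.
\end{corollary}

\begin{proof}
We may assume that $\delta$ is large. The twists have $n=\delta/2+O(1)$ and $N\le2\delta+O(1)$, so we can take $\kappa=4+O(1/\delta)$. The set of singular fibres of $E_0^D$ determines $D$ up to a scalar and finitely many choices. Allowing for automorphisms of $\PP^1$, the fibres of $Z\dashrightarrow\sM_n$ have dimension at most $4$. Apply Theorem \ref{main}(b) to the image, and note that $c=4\sqrt3<7$ for $\kappa=4$.
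\end{proof}

\begin{example}\label{sharp}
Take an elliptic surface over $\PP^1$ of height $n_0$ and rank $r\ge1$. It has at least three singular fibres, by the classical bound $r\le N-4$. Its pullback under a general map $\varphi:\PP^1\to\PP^1$ of degree $e\ge2$ has height $n=en_0$ and rank at least $r$. The singular fibres of the pullback determine $\varphi$ up to finitely many choices. Hence
$$
\dim\MW_{n,r}\ge 2e-2=\frac{2n}{n_0}-2 .
$$
Shioda's curve has $n_0=60$, so a term linear in $n$ is needed in Theorem \ref{main} for every $r\le68$. Moreover, suppose that the coefficient $440/(r+40)$ could be replaced by a function $\gamma(r)=o(1/r)$. Then every surface over $\PP^1$ would satisfy $n_0\ge2/\gamma(r)$, and its rank would be $o(n_0)$.
\end{example}

\end{document}
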